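# Equations and Syzygies of the Secant Varieties of (1,d)-polarized Abelian Surfaces

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

This paper concerns the ideal of a general complex abelian surface $A\subseteq\mathbf P^{d-1}$, embedded by a line bundle of type $(1,d)$, and the ideals of all its secant varieties. Let $\sigma_k(A)$ be the closure of the union of the spans of $k$ points of $A$, so that $\sigma_1(A)=A$. Its ideal $I_k$ in the polynomial ring $S$ contains no form of degree $\le k$. Put $\beta_{j,n}(I_k)=\dim\operatorname{Tor}_j^S(I_k,\mathbf C)_n$. One says that $\sigma_k(A)$ has *property $N_{k+1,p}$* if $S/I_k$ is normal and $\beta_{j,n}(I_k)=0$ for $j<p$ and $n>k+1+j$. For $k=1$ this is property $N_p$.

The surface itself is projectively normal for $d\ge7$ ([La], [FG]). Gross and Popescu [GP] proved that its ideal is generated by quadrics for $d\ge10$, and by $4\times4$ pfaffians if $d$ is also even. They conjectured property $N_{[d/2]-4}$. Later work gives $N_p$ under bounds quadratic in $p$ ([KL], [It]), the best being Rojas' bound $d>(p+2)^2$ for $p\ge1$ [Ro].

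For secant varieties, Ein, Niu and Park [ENP] proved $N_{k+1,p}$ for curves of genus $g$ and degree at least $2g+2k+p-1$. Choi, Lacini, Park and Sheridan [CLPS] proved it for sufficiently positive embeddings of surfaces. The effective results of [CP] and [Lac] concern $k=2$ and adjoint bundles, and do not cover our situation. We prove the following

**Theorem A.** *Let $k\ge1$, $d\ge6k-1$, and let $A$ be a general $(1,d)$-polarized abelian surface.*

*a) For $p\ge0$, $\sigma_k(A)$ has property $N_{k+1,p}$ if and only if*
$$d\ge 6k+3p+1.$$

*b) If $d\ge6k+4$, then $I_k$ is minimally generated by $\frac d{k+1}\binom{d-3k-4}{k}$ pfaffians of skew-symmetric $(2k+2)\times(2k+2)$ matrices of linear forms, each of rank at most two on $A$.*

The theorem of [GP] is the case $k=p=1$. Taking $k=1$ also shows that the conjecture above holds only for $d=10,11,13$.

We deduce Theorem A from a description of the whole Betti table. Let $E$ be a very general elliptic curve and $\mathbf P^{n-1}$ a complete linear system of degree $n$ on it. Let $\mathcal K_n$ be the bundle of rank $n-1$ on $\mathbf P^{n-1}$ whose fibre at a divisor $D$ is the kernel of differentiation $H^0(\mathcal O_{2D})/\mathbf C\to H^0(\omega_E|_D)$.

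**Theorem B.** *Let $d\ge6k+1$ and let $A$ be general. Then for all $j\ge0$ and $n>k$,*
$$\beta_{j,n}(I_k)=\frac dn\,h^{\,n-k-1-j}\big(\mathbf P^{n-1},(\wedge^k\mathcal K_n)(d-n)\big),$$
*except that for $k\ge2$ and $n=d/2$ only the inequality $\le$ is asserted. Moreover $\beta_{j,n}(I_k)=0$ unless $n-j\in\{k+1,2k,2k+1,2k+2\}$.*

We evaluate the right hand side in closed form only for $3n<d$. We do not treat $d\le6k-2$, nor do we identify the special surfaces for which the theorems fail.

In §1 we express the syzygies of $\sigma_k$ through the cohomology of the ideal of the big diagonal in $A^n$. This is in the spirit of Voisin's description of Koszul cohomology [Vo], and rests on Haiman's theorems. In §2 we study the quasi-invariants of Chalykh and Veselov [CV] on $E^n$. In §3 we let $A$ tend to a product $E\times F$, and show that the ideal of the big diagonal turns into the sheaf of quasi-invariants. For $d\ne2n$ its cohomology does not jump in the limit. The theorems are proved in §4.

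In this degeneration the embedded surface tends to the tangent developable of $E$. The method is therefore a relative of the one used for rational curves in [AFPRW], and of the translation scrolls of [GP]. A link between the big diagonal and Cherednik algebras, which act on quasi-invariants, is known from [GS]. Rank two sheaves on $E\times F$, as in our last proof, are used for strange duality in [BMOY].

## §1. Secant varieties and the big diagonal.

Let $X$ be a smooth irreducible surface and $X^{(q)}=X^q/\mathfrak S_q$. Sheaves on $X^q$ are pushed forward to $X^{(q)}$ without change of notation. For a line bundle $\mathcal L$, we write $\mathcal L_{(q)}$ for the descent of $\mathcal L^{\boxtimes q}$. We use the same conventions for curves.

For $B\subseteq\{1,\dots,q\}$, let $\mathcal I_B$ be the ideal of the reduced union of the diagonals $\Delta_{ij}$ with $i,j\in B$. Let $\mathfrak h_B\subseteq\mathbf C^B$ be the space of vectors with sum zero. When $B$ is the whole set we write $\mathcal I_q$ and $\mathfrak h_q$. Let $\mathcal J_{k,q}$ be the ideal of the reduced locus $\Sigma_{k,q}\subseteq X^{(q)}$ of cycles supported on at most $k$ points.

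We need two theorems of Haiman.

* **(H1)** For $X=\mathbf C^2$ with coordinates $x,y$, the ideal $\mathcal I_q$ is a free $\mathbf C[y_1,\dots,y_q]$-module ([H1], 3.8.1 and 3.8.3).
* **(H2)** For $X=\operatorname{Spec}R$, the sections of $(\mathcal O^{[k]})^{\otimes l}$ on the Hilbert scheme $X^{[k]}$ are generated over $\mathcal O(X^{(k)})$ by $R^{\otimes l}$ ([H2], Theorem 2.1; see [Sc] for arbitrary surfaces).

Define a complex $C^k$ on $X^{(q)}$ by
$$C^k_j=\Big(\bigoplus_{|B|=k+1+j}\mathcal I_B\otimes\wedge^j\mathfrak h_B\Big)^{\mathfrak S_q}.$$
The component of the differential from $B$ to $B\setminus\{i\}$ is the inclusion of ideals tensored with contraction by the $i$-th coordinate. Summation gives an augmentation $C^k_0\to\mathcal O$.

**Lemma 1.1.** *For $q>k$, $C^k$ is a resolution of $\mathcal J_{k,q}$.*

Proof: We first show that $C^k\to\mathcal O\to0$ is exact off $\Sigma_{k,q}$. Define $\tilde C^k$ in the same way as $C^k$, with terms $(\bigoplus_{|B|=k+j}\mathcal I_B\otimes\wedge^j\mathbf C^B)^{\mathfrak S_q}$. Over $\operatorname{Spec}R\subseteq X$, the complex $\tilde C^0$ is the exact Koszul complex with terms $\wedge^jR\otimes S^{q-j}R$. It is isomorphic to $C^0\to\mathcal O$, which settles $k=0$.

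Étale locally near a cycle $\sum_{a=1}^rq_ax_a$, the complex $\tilde C^k$ is the direct sum, over $k_1+\dots+k_r=k$, of the external products of the complexes $\tilde C^{k_a}$ on $X^{(q_a)}$. If $r>k$ some $k_a$ is zero. So $\tilde C^k$ is exact off $\Sigma_{k,q}$.

Contraction by the sum of the coordinates gives exact sequences
$$0\to C^{k-1}_j\to\tilde C^k_j\to C^k_{j-1}\to0,$$
compatible up to sign with the differentials. Off $\Sigma_{k,q}$ the connecting maps $H_j(C^k)\to H_j(C^{k-1})$ are thus isomorphisms. For $j=0$ they commute with the augmentations, as one sees by lifting $f\in\mathcal I_B$ to $f\otimes(1,\dots,1)/|B|$. Our first claim follows by induction on $k$.

The lemma may be checked on completions, so we may assume $X=\mathbf C^2$. By (H1) all terms of the augmented complex are projective over $\mathbf C[y]^{\mathfrak S_q}$. In this ring let $\mathfrak b_l$ be the ideal of the locus where the $y_i$ take at most $l$ values. It has height $q-l$ if $l\ge1$, and $\mathfrak b_0=(1)$. So the local cohomology $H^i_{\mathfrak b_l}$ of each term vanishes for $i<q-l$.

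The augmented complex has length $q-k$, and its homology is supported on $V(\mathfrak b_k)$. By the acyclicity lemma it resolves a quotient $\mathcal O/\mathcal J'$. It follows that $H^0_{\mathfrak b_{k-1}}(\mathcal O/\mathcal J')=0$.

Clearly $\mathcal J'\subseteq\mathcal J_{k,q}$. At a point $(x_i)\in X^q$ with exactly $k$ distinct entries, $\sum_{|B|=k+1}\mathcal I_B$ is the sum of the ideals of the $\Delta_{ij}$ through that point, and this sum is radical. Hence $\mathcal J_{k,q}/\mathcal J'$ is supported on $\Sigma_{k-1,q}\subseteq V(\mathfrak b_{k-1})$, and is therefore zero. •

Now let $X$ be projective and $\mathcal L$ very ample with no higher cohomology. Put $V=H^0(\mathcal L)$, $S=\operatorname{Sym}V$, and
$$H^i_{k,q}=H^i(\mathcal J_{k,q}\otimes\mathcal L_{(q)}),\qquad T^i_{k,n}=\big(H^i(X^n,\mathcal I_n\otimes\mathcal L^{\boxtimes n})\otimes\wedge^{n-k-1}\mathfrak h_n\big)^{\mathfrak S_n}.$$
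A form vanishes on the span of $k$ points exactly when its polarization vanishes on all tuples made from these points. Thus $H^0_{k,q}$ is the degree $q$ part of the ideal $I_k$ of $\sigma_k(X)$.

**Proposition 1.2.** *Let $n>k$, and suppose $H^i_{k,q}=0$ for all $i>0$ and $q<n$. Then*
$$\operatorname{Tor}_j^S(I_k,\mathbf C)_n\cong T^{n-k-1-j}_{k,n}\quad(j\ge0),\qquad H^i_{k,n}\cong T_{k,n}^{n-k-1+i}\quad(i>0).$$

Proof: For affine $U\subseteq X$ put $R_U=\Gamma(U,\mathcal L)$, and consider the ideal
$$J_U=\bigoplus_q\Gamma(U^{(q)},\mathcal J_{k,q}\otimes\mathcal L_{(q)})\subseteq\operatorname{Sym}R_U.$$
Summed over $q$, Lemma 1.1 gives a linear free resolution of $J_U$. Hence the Koszul complex with terms $\wedge^jR_U\otimes(J_U)_{n-j}$ has homology only at $j=n-k-1$. Functorially in $U$, that homology is $\Gamma(U^n,\mathcal I_n\otimes\mathcal L^{\boxtimes n}\otimes\wedge^j\mathfrak h_n)^{\mathfrak S_n}$.

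Taking Čech complexes for a cover of $X^{(n)}$ by sets $U^{(n)}$, and using the Künneth formula, we get a spectral sequence
$$E_1^{-j,i}=\wedge^jV\otimes H^i_{k,n-j}\ \Longrightarrow\ T_{k,n}^{n-k-1+i-j}.$$
By hypothesis only the row $i=0$ and the column $j=0$ are non-zero, and the row is the Koszul complex of $I_k$. •

The induction in the next proof follows [CLPS].

**Proposition 1.3.** *a) If $H^1_{l,q}=0$ for all $q$ and all $l\le k$, then $S/I_k$ is normal.*

*b) If $\mathcal L$ is $(2k-1)$-very ample and some $H^1_{k,q}\ne0$, then $S/I_k$ is not normal.*

Proof: Let $\mathbf V_k$ be the total space of $(\mathcal L^{[k]})^*$. Its points are pairs $(\xi,\varphi)$ with $\xi\in X^{[k]}$ and $\varphi\in H^0(\mathcal L|_\xi)^*$. The graded ring $\bar R_k=\mathcal O(\mathbf V_k)$ is normal and contains $S/I_k$. In the same way $\operatorname{Sym}R_U/J_U$ embeds in the ring of functions over $U^{[k]}$. By gluing we obtain an injection
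$$H^0(\mathcal L_{(q)}|_{\Sigma_{k,q}})\hookrightarrow(\bar R_k)_q.$$
The cokernel of the map from $S^qV$ to the left hand side is $H^1_{k,q}$.

Under the hypothesis of b), $\mathbf P(\mathcal L^{[k]})\to\sigma_k(X)$ is a birational morphism, so $\bar R_k$ is the normalization of $S/I_k$. This proves b).

For a) we show by induction that $S\to\bar R_k$ is onto, starting from $\bar R_0=\mathbf C$. Adding a point outside $\xi$ and extending $\varphi$ by zero defines a map $\mathbf V_{k-1}\times X\dashrightarrow\mathbf V_k$, regular off a set of codimension two. As $X$ is projective, it induces $\bar R_k\to\bar R_{k-1}$. It suffices to lift to $S$ an element $g$ of the kernel, of degree $q$.

Let $\gamma(\xi,\varphi)$ be the determinant of the pairing $(a,s)\mapsto\varphi(as)$ on $\mathcal O_\xi\times\mathcal L|_\xi$. Over reduced $\xi$ it is the product of the $k$ coordinates of $\varphi$, and $g$ vanishes wherever one of these does. Also $\gamma$ does not vanish identically over a general non-reduced $\xi$, since such a $\xi$ is Gorenstein. Hence $g/\gamma$ is a regular section of
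$$S^{q-k}\mathcal L^{[k]}\otimes\det\mathcal O^{[k]}\otimes\det\mathcal L^{[k]}.$$

Let $U$ be affine with $\mathcal L|_U$ trivial. By (H2), over $U^{[k]}$ this section comes from $S^{q-k}R_U\otimes\wedge^k\mathcal O(U)\otimes\wedge^kR_U$; the coefficients in $\mathcal O(U^{(k)})$ are absorbed by the middle factor. Now
$$\gamma\cdot(a_1\wedge\dots\wedge a_k)(s_1\wedge\dots\wedge s_k)=\det\big(\varphi(a_is_j)\big)$$
comes from $S^kR_U$. So $g$ comes from $S^qR_U$, uniquely modulo $J_U$. These elements glue to a section of $\mathcal L_{(q)}|_{\Sigma_{k,q}}$, which lifts to $S^qV$ because $H^1_{k,q}=0$. •

## §2. Quasi-invariants on elliptic curves.

Let $E$ be an elliptic curve with flat coordinate $z$, let $L$ be a line bundle of degree $d>0$, and let $n\ge2$. Put $\partial_{ij}=(\partial_{z_i}-\partial_{z_j})/2\pi\sqrt{-1}$. A function $g$ on an open subset of $E^n$ is *quasi-invariant* if $\partial_{ij}g=0$ on $\Delta_{ij}$ for all $i<j$. Equivalently, its odd part under each transposition $(ij)$ vanishes to order three on $\Delta_{ij}$. These functions form a coherent sheaf $\mathbf Q$ on $E^{(n)}$.

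Let $\mathcal Q\subseteq L^{\boxtimes n}$ be the sheaf of sections whose even part under each $(ij)$ vanishes to order four on $\Delta_{ij}$. The alternating functions form a line bundle $\mathcal S$ on $E^{(n)}$, locally generated by an equation $\delta$ of the big diagonal $\Delta$. We have
$$\mathcal Q=\mathbf Q\otimes\mathcal S\otimes L_{(n)}.$$

Write $\mathcal O_D$ and $\mathcal O_{2D}$ for the bundles on $E^{(n)}$ with fibres $H^0(\mathcal O_D)$ and $H^0(\mathcal O_{2D})$. The map $d/dz:\mathcal O_{2D}/\mathcal O\to\mathcal O_D$ is surjective. Its kernel $\mathcal K=\mathcal K_n$ is a bundle of rank $n-1$.

**Lemma 2.1.** $\wedge^k\mathcal K\cong(\mathbf Q\otimes\wedge^k\mathfrak h_n)^{\mathfrak S_n}$.

Proof: Send $h\in\mathcal K$ to $(h(z_1),\dots,h(z_n))\in\mathbf C^n/\mathbf C\cong\mathfrak h_n$, and take exterior powers. The left side is locally free and the right side is torsion-free, so we need only check the claim where just two points $z_1,z_2$ come together.

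Use the coordinate $u=z-(z_1+z_2)/2$, in which these points are $\pm s$. The kernel of $d/dz$ on $\mathcal O_{2D}$ is spanned by the locally constant functions and by $u^3-3s^2u$, whose values are $\mp2s^3$. Write $\mathfrak h_n=\mathfrak h^+\oplus\mathfrak h^-$ under $(12)$, with $\dim\mathfrak h^-=1$. Both sides are then generated by $\wedge^k\mathfrak h^+$ and $s^3\mathfrak h^-\otimes\wedge^{k-1}\mathfrak h^+$. •

Let $a:E^{(n)}\to E$ be the sum map and $\mathbf P=|B|\cong\mathbf P^{n-1}$ its fibre over $0$. The universal divisor in $E\times\mathbf P$ has class $B\boxtimes\mathcal O(1)$. This gives exact sequences on $\mathbf P$:
$$0\to\mathcal O\to\mathcal O_D\to\mathcal O(-1)^n\to\mathcal O\to0,\qquad 0\to\mathcal O\to\mathcal O_{2D}\to\mathcal O(-2)^{2n}\to\mathcal O\to0.$$
Consequently there is an exact sequence
$$0\to\mathcal K\to\mathcal F\to\mathcal G\to0,\qquad\mathcal F=\mathcal O(-2)^{2n},\tag{1}$$
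where $\mathcal G$ contains $\mathcal O$ and has a filtration with quotients $\mathcal O,\Omega^1_{\mathbf P},\mathcal O$. In particular, on $\mathbf P$ we have $\det\mathcal K=\mathcal O(-3n)$ and $\mathcal S=\det\mathcal O_D=\mathcal O(-n)$.

**Lemma 2.2.** *If $\mathcal V$ is a translation-equivariant bundle on $E^{(n)}$, then $h^i(\mathcal V\otimes L_{(n)})=\frac dn h^i(\mathbf P,\mathcal V(d))$. In particular*
$$\dim\big(H^i(E^n,\mathcal Q)\otimes\wedge^{n-k-1}\mathfrak h_n\big)^{\mathfrak S_n}=\tfrac dn\,h^i\big(\mathbf P,(\wedge^k\mathcal K)(d-n)\big).$$

Proof: The base change of $a$ by multiplication $[n]$ is the projection $E\times\mathbf P\to E$. There $\mathcal V\otimes L_{(n)}$ becomes $L'\boxtimes\mathcal V(d)$ with $\deg L'=nd$. So $[n]^*R^ia_*(\mathcal V\otimes L_{(n)})=L'\otimes H^i(\mathbf P,\mathcal V(d))$. Thus this direct image has no $H^1$, and has degree $\frac dnh^i(\mathbf P,\mathcal V(d))$. For the second assertion use Lemma 2.1 and $\wedge^{n-k-1}\mathfrak h_n\otimes\mathrm{sgn}=\wedge^k\mathfrak h_n$. •

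**Proposition 2.3.** *Let $1\le k<n$ and put $h^i(e)=h^i(\mathbf P,(\wedge^k\mathcal K)(e))$. Then*

*(i) $h^i(e)=0$ if $i>0$ and $e>2n$;*

*(ii) $h^i(e)=0$ if $0<i<k-1$;*

*(iii) $h^i(e)=0$ if $i>k$ and $e\ge2k$, or if $i>k+1$ and $e>2k-n$;*

*(iv) $h^k(e)\neq0$ if $2k\le e\le2n$;*

*(v) $h^0(n)=0$ if $k=1$ and $n\ge3$.*

Proof: Put $j=n-1-k$, so that $\wedge^k\mathcal K=(\wedge^j\mathcal K^*)(-3n)$. From (1) we get exact complexes
$$0\to S^j\mathcal G^*\to S^{j-1}\mathcal G^*\otimes\mathcal F^*\to\dots\to\wedge^j\mathcal F^*\to\wedge^j\mathcal K^*\to0,\tag{2}$$
$$0\to\wedge^k\mathcal K\to\wedge^k\mathcal F\to\wedge^{k-1}\mathcal F\otimes\mathcal G\to\dots\to S^k\mathcal G\to0.\tag{3}$$

Twist (2) by $\mathcal O(e-3n)$. The term containing $\wedge^s\mathcal F^*$ is filtered by bundles $(S^cT_{\mathbf P})(b)$ with $b=e-3n+2s$. By the Euler sequence these have cohomology only in degrees $0,n-2,n-1$, and only in degree $0$ if $b>-n$. This gives (i) and (ii). For $e=2n$ only the leftmost term has higher cohomology, so
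$$h^k(2n)=h^{n-1}\big((S^j\mathcal G^*)(-n)\big)=h^0(S^j\mathcal G)>0.$$

Now twist (3) by $\mathcal O(e)$. The bundles $\mathcal F(2)$ and $\mathcal G(2)$ are $0$-regular in the sense of Castelnuovo and Mumford, hence so are their tensor products. For $e\ge2k$, all terms of this resolution of $(\wedge^k\mathcal K)(e)$ are therefore $0$-regular. This gives the first half of (iii). It also shows that $H^k((\wedge^k\mathcal K)(e))$ is a quotient of $H^0((S^k\mathcal G)(e))$, so that $h^k(e)=0$ implies $h^k(e+1)=0$. Thus (iv) follows from the case $e=2n$.

The terms of this resolution are filtered by bundles $(S^c\Omega^1)(b)$ with $b-c\ge e-2k$. Each is the kernel of a surjection from a sum of copies of $\mathcal O(b-c)$ to a sum of copies of $\mathcal O(b-c+1)$. If $e-2k>-n$, they have no cohomology above degree one. This completes (iii).

For (v), let $W=H^0(B)$. By Lemma 2.1, the sections of $(\mathcal O\oplus\mathcal K)\otimes B_{(n)}$ are the tensors in $W\otimes S^{n-1}W$ killed by the Wronskian $\wedge^2W\to H^0(B^2)$ in the first two factors. The vanishing theorem for Koszul modules [AFPRW] says, in dual form, the following. If a linear map on $\wedge^2W$ kills no non-zero decomposable vector, then for $m\ge\dim W-2$ every tensor in $W\otimes S^mW$ killed by it is symmetric. The Wronskian satisfies this hypothesis. Hence $H^0(\mathcal K\otimes B_{(n)})=0$, and we apply Lemma 2.2 with $L=B$. •

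## §3. Degeneration to a product of elliptic curves.

### §3.1. The family.

We work in the analytic topology unless stated otherwise, and write $\mathbf e(x)=\exp(2\pi\sqrt{-1}x)$. Fix $\tau_1,\tau_2$ in the upper half-plane. For $t$ in a small disc put
$$A_t=\mathbf C^2/\langle(1,0),(0,1),(\tau_1,dt),(t,\tau_2)\rangle.$$
Let $\mathcal L_t$ be the line bundle whose sections are the functions of period $1$ in $z$ and $w$ satisfying
$$s(z+\tau_1,w+dt)=\mathbf e(-dz)s(z,w),\qquad s(z+t,w+\tau_2)=\mathbf e(-w-\tau_2/2)s(z,w).$$
We obtain a family $(\mathcal A,\mathcal L)$ of $(1,d)$-polarized surfaces. Its central fibre is $(E\times F,L\boxtimes\Theta)$, with $\deg L=d$ and $\deg\Theta=1$. Up to scaling, $\tau_1,t,\tau_2$ are the coordinates of the Siegel upper half-space.

**Theorem 3.1.** *For $t$ outside a countable set, and for every $n$, $i$ and representation $\rho$ of $\mathfrak S_n$,*
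$$\dim\big(H^i(A_t^n,\mathcal I_n\otimes\mathcal L_t^{\boxtimes n})\otimes\rho\big)^{\mathfrak S_n}\le\dim\big(H^i(E^n,\mathcal Q)\otimes\rho\big)^{\mathfrak S_n}.$$
*Equality holds if $d\neq2n$, and also if the right hand side is non-zero for at most one $i$.*

Let $\mathcal M=\mathcal I_n\otimes\mathcal L^{\boxtimes n}$ on the fibre power $\mathcal A^n$. The sheaves $\mathcal M/t^r$ live on the topological space $E^n\times F^n$. We shall push them forward by the projection $\pi$ to $E^n$.

For a local section $f$ of $L$, expand in powers of $t$ the series
$$s_f=\sum_{m\in\mathbf Z}\mathbf e(m^2\tau_2/2+mw)\,f(z+mt).\tag{4}$$
It satisfies the functional equations above. Applied in each variable, (4) gives a map $L^{\boxtimes n}[t]/t^r\to\pi_*(\mathcal L^{\boxtimes n}/t^r)$. This is an isomorphism for $r=1$, hence for all $r$.

Put
$$\vartheta(w)=\sum_m\mathbf e(m^2\tau_2/2+mw),\qquad\theta_\mu(u)=\sum_{l\equiv\mu\ (2)}\mathbf e(l^2\tau_2/4+lu/2).$$
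Restrict $s_f$ to $\Delta_{ij}$ and group the terms by $\mu=m_i+m_j$ and $l=m_i-m_j$. The Fourier coefficients in $w$ are then non-zero multiples of translates of $\theta_\mu(t\partial_{ij})f|_{\Delta_{ij}}$.

The even functions $\theta_0(2u),\theta_1(2u)$ define the double cover $F\to\mathbf P^1$. So the span of $\theta_0,\theta_1$ has a basis $\phi_0=1+O(u^2)$, $\phi_2=u^2+O(u^4)$. Define
$$P_tf=\Big(\phi_0(t\partial_{ij})f|_{\Delta_{ij}},\ t^{-2}\phi_2(t\partial_{ij})f|_{\Delta_{ij}}\Big)_{i<j}.$$
This makes sense globally, because near $\Delta_{ij}$ the operator $\partial_{ij}$ commutes with the transition functions of $L^{\boxtimes n}$. Let $\mathcal H_r$ be the kernel of $P_t$ on $L^{\boxtimes n}[t]/t^r$. Then
$$\mathcal H_1=\mathcal Q,\qquad t^2\pi_*(\mathcal M/t^r)\subseteq\mathcal H_r\subseteq\pi_*(\mathcal M/t^r).\tag{5}$$

### §3.2. The direct image.

We first study $P_t$ on polynomials. Let $Q\subseteq\mathbf C[z_1,\dots,z_n]$ be the ring of quasi-invariants and $\delta=\prod_{i<j}(z_i-z_j)$. Then $\ker P_0=\delta Q$.

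**Lemma 3.2.** *Let $n=3$ and $H=\{z_1+z_2+z_3=0\}$. The cokernel $N$ of*
$$P_t:\mathbf C[H][t]\to\bigoplus_{i<j}\mathbf C[H\cap\Delta_{ij}][t]^{\oplus2}$$
*is free over $\mathbf C[t]$.*

Proof: The module $N$ is graded, with $\deg t=1$. The quasi-invariants on $H$ have Hilbert series $(1+2x^4+2x^5+x^9)/((1-x^2)(1-x^3))$ by [FV]. So $N/tN$ has Hilbert series
$$\frac{3(1+x^2)}{1-x}-\frac1{(1-x)^2}+\frac{x^3(1+2x^4+2x^5+x^9)}{(1-x^2)(1-x^3)}=2+x+3x^2+3x^3+x^4+x^5+x^7.$$
Thus $N$ has twelve generators, and it suffices to find twelve independent functionals on $\operatorname{coker}P_1$.

Applying a functional to $\mathbf e(p\cdot z)$ identifies the dual of $\mathbf C[H]$ with the power series on $p_1+p_2+p_3=0$. For $\{i,j,l\}=\{1,2,3\}$, the transpose of the $(i,j)$ component of $P_1$ has image
$$W_l=\{\theta_0(p_i-p_j)g_0(p_l)+\theta_1(p_i-p_j)g_1(p_l)\}.$$
We need twelve independent triples in $W_1\oplus W_2\oplus W_3$ with sum zero.

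The addition formula $\vartheta(x)\vartheta(y)=\sum_{\mu=0,1}\theta_\mu(x+y)\theta_\mu(x-y)$ shows that $\vartheta(w+p_i)\vartheta(w+p_j)g(p_l)\in W_l$ for all $w$ and $g$. Put $\Phi_w=\prod_l\vartheta(w+p_l)$ and $\zeta_l=(\vartheta'/\vartheta)(w+p_l)$. Then $W_l$ contains $\Phi_w$, $\partial_w\Phi_w=(\zeta_1+\zeta_2+\zeta_3)\Phi_w$, $p_l\Phi_w$ and $\zeta_l\Phi_w$. So we have the triples
$$(1,-1,0)\Phi_w,\quad(-1,0,1)\Phi_w,\quad(p_1,p_2,p_3)\Phi_w,\quad(-\zeta_2-\zeta_3,\zeta_2,\zeta_3)\Phi_w.$$
As $p$ varies, the functions $w\mapsto\Phi_w(p)$ span $H^0(F,\Theta^3)$. We may therefore choose three values of $w$ for which the $\Phi_w$ are independent.

The third component of a relation among the resulting twelve triples reads $\sum_w(b_w+c_wp_3+c'_w\zeta_3)\Phi_w=0$. Translating $p$ by $(0,-1,1)$ gives $c_w=0$. Translation by $(0,-\tau_2,\tau_2)$ multiplies all the $\Phi_w$ by the same factor and adds a non-zero constant to $\zeta_3$, so $c'_w=0$. Then $b_w=0$, and the relation is trivial. •

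We use two theorems of Berest, Etingof and Ginzburg [BEG] on the ring of differential operators with rational coefficients that preserve $Q$. By conjugation they apply equally to $\delta Q$.

* **(B1)** This ring is simple.
* **(B2)** Its $\mathfrak S_n$-invariant part is the spherical Cherednik algebra. In particular, every invariant polynomial symbol on $T^*\mathbf C^n$, homogeneous along the fibres, is the principal symbol of an invariant operator in it.

Since $\delta Q$ is dense in the completed stalks of the analytic sheaf $\ker P_0$, an operator carrying $\delta Q$ into $\mathbf C[z]$, or into $\delta Q$, has the same property on holomorphic germs.

**Definition.** A *trivialization* of $\mathcal H_r$ over an open subset of $E^{(n)}$ is an operator $U=1+tU_1+\dots+t^{r-1}U_{r-1}$ with $U\mathcal Q\subseteq\mathcal H_r$. Here the $U_i$ are $\mathfrak S_n$-invariant differential operators with poles along $\Delta$.

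By the $t$-adic filtration, a trivialization is an isomorphism $\mathcal Q[t]/t^r\to\mathcal H_r$.

**Proposition 3.3.** *Trivializations exist locally on $E^{(n)}$.*

Proof: At a given point of $E^n$, the indices fall into clusters on which the coordinates agree. Taking products over the clusters, it suffices to construct $U$ on $\mathbf C^n$ for every $n$.

Let $\mathbf W$ be the Weyl algebra of $\mathbf C^n$. Composition with $P_t$ is a map of right $\mathbf W$-modules
$$\mathbf W[t]/t^r\to\bigoplus_{i<j}\big(\mathbf W/(z_i-z_j)\mathbf W\big)^{\oplus2}[t]/t^r.$$
Let $\mathcal P_r$ be its kernel and $\mathcal N_r$ its cokernel. Thus $\mathcal P_1$ consists of the operators with image in $\delta Q$.

Consider the products $uv$, with $u\in\mathcal P_1$ and $v$ an operator with rational coefficients such that $v(\delta Q)\subseteq\mathbf C[z]$. They span a two-sided ideal, containing $\delta^4$, in the ring of operators preserving $\delta Q$. By (B1) we can write $1=\sum u_av_a$. The dual basis lemma shows that $\mathcal P_1$ is projective over $\mathbf W$. If the $u_a$ lift to $\tilde u_a\in\mathcal P_r$, then the average of $\sum\tilde u_av_a$ over $\mathfrak S_n$ is a trivialization.

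So we must show that $\mathcal P_r\to\mathcal P_1$ is onto for all $r$. This is equivalent to the surjectivity of all the maps $\mathcal P_{r+1}\to\mathcal P_r$, and also to the freeness of every $\mathcal N_r$ over $\mathbf C[t]/t^r$. We use induction on $n$.

For $n=2$, the images of $1$ and $(z_1-z_2)^2$ generate the target modulo $t$, so $\mathcal N_r=0$.

For $n=3$, split off the variable $z_1+z_2+z_3$ and work on $H$. By the case $n=2$, $\mathcal N_r$ is supported at the origin. By Kashiwara's equivalence it is the tensor product of the delta module with $\mathcal N_r\otimes_{\mathbf W}\mathbf C[H]=N/t^rN$. This is free by Lemma 3.2.

For $n\ge4$, regard the $\mathcal P_r$ as quasi-coherent algebraic sheaves on $\mathbf C^n$ through right multiplication. Let $\Omega$ be the complement of the small diagonal. Near a point of $\Omega$, $\mathcal P_1$ is the tensor product of the corresponding modules for the clusters. By induction,
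$$0\to\mathcal P_1\xrightarrow{t^r}\mathcal P_{r+1}\to\mathcal P_r\to0$$
is therefore exact on $\Omega$. The small diagonal has codimension at least three and $\mathcal P_1$ is projective over $\mathbf C[z]$, so $H^1(\Omega,\mathcal P_1)=0$. Finally $\Gamma(\Omega,\mathcal P_r)=\mathcal P_r$, because the coefficients of an operator extend across the small diagonal. •

**Proposition 3.4.** *If $d\ne2n$, then $\mathcal H_r$ has a global trivialization.*

Proof: Let $\mathcal D$ be the sheaf on $E^{(n)}$ of invariant differential operators on $L^{\boxtimes n}$, with poles along $\Delta$, that preserve $\mathcal Q$. Two local trivializations differ by a section of $1+t\mathcal D[t]/t^r$. By Proposition 3.3, the obstruction to extending a trivialization from $r$ to $r+1$ lies in $H^1(\mathcal D)$. We show that this group vanishes.

Filter $\mathcal D$ by order. If $u$ preserves $\mathcal Q$, then $u^m\delta^4$ is a holomorphic operator for every $m$. So the principal symbol of $u$ is holomorphic. With (B2) this gives $\operatorname{gr}\mathcal D=(\operatorname{Sym}T_{E^n})^{\mathfrak S_n}$.

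Next let $u$ have order $m$, and put $u'=\delta^{-2}u\delta^2$ in flat coordinates. Near a general point of $\Delta_{ij}$, the sheaf $\delta^{-2}\mathcal Q$ consists of the Laurent series in $x=z_i-z_j$ with exponents in $\{-1,1,2,3,\dots\}$. This space is its own annihilator for the residue pairing in $x$. Hence the formal adjoint $u'^*$ also preserves $\delta^{-2}\mathcal Q$. So the operator $u'-(-1)^mu'^*$, of order at most $m-1$, has holomorphic symbol. It follows that the coefficients of $u'$ of order $m-1$ are holomorphic too.

Thus $\mathcal D_{\le m}/\mathcal D_{\le m-2}$ is the same as for the invariant holomorphic operators on $L^{\boxtimes n}(-2\Delta)$. The spectral sequence of the filtration therefore begins with
$$H^*(\operatorname{gr}\mathcal D)=\big(\mathbf C[p_1,\dots,p_n]\otimes\wedge(\eta_1,\dots,\eta_n)\big)^{\mathfrak S_n},\qquad d_1=\sum c_{ij}\,\eta_j\,\partial/\partial p_i.$$
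Here the $\eta_j$ are the standard basis of $H^1(\mathcal O_{E^n})$, and $(c_{ij})$ is, up to a non-zero factor, the first Chern class of $L^{\boxtimes n}(-2\Delta)$. That class is the Hermitian form
$$d\sum|z_i|^2-2\sum_{i<j}|z_i-z_j|^2,$$
with eigenvalues $d$ and $d-2n$. So our complex is the invariant part of a polynomial de Rham complex, and is exact in positive degrees. The filtration is exhaustive and bounded below, and $E^{(n)}$ is compact. Hence $H^1(\mathcal D)=0$. •

### §3.3. The higher direct images.

**Proposition 3.5.** *There is an integer $c$, independent of $r$, such that $t^c$ kills $R^i\pi_*(\mathcal M/t^r)$ for all $i>0$.*

Proof: Let $\mathcal Y$ be the family of groups $\mathbf C^2/\langle(0,1),(t,\tau_2)\rangle$, $t\in\mathbf C$. It is the total space of a vector bundle on $F$ with fibre coordinates $(z,t)$, and so is algebraic. Let $Y$ be its fibre at $t=1$. Dividing $z$ by $t$ identifies the part $t\ne0$ of the fibre power $\mathcal Y^n$ with $Y^n\times\mathbf C^*$. We do not distinguish line bundles on $F^n$ from their pull-backs.

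For a bounded complex $\mathcal C$ of coherent algebraic sheaves on $\mathcal Y^n$, let $\mathsf h^i(\mathcal C)$ be the direct sum, over $r$, of the stalks at $z=0$ of $R^i\pi_*(\mathcal C^{an}\otimes^L\mathcal O/t^r)$. We regard it as a $\mathbf C[t]$-module modulo the Serre subcategory of modules killed by a power of $t$. This cohomological functor vanishes on complexes supported on $t=0$. It thus descends to $D^b(Y^n\times\mathbf C^*)$, and by pull-back gives a functor on $D^b(Y^n)$.

Call a complex *good* if $\mathsf h^i=0$ for $i>0$. Goodness is preserved by extensions, by direct summands and by the shift $[1]$.

A neighbourhood of $\{x\}\times F^n$ in $\mathcal A^n$ is isomorphic to one of $\{0\}\times F^n$ in $\mathcal Y^n$, with $\mathcal L^{\boxtimes n}$ corresponding to $\Theta^{\boxtimes n}$. So we must show that $\Theta^{\boxtimes n}$ times the ideal of $\bigcup_{(i,j)\in G}\Delta_{ij}\subseteq Y^n$ is good, for each of the finitely many sets $G$ of pairs.

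By the trace map we may first pull back by the finite étale map $[m]$ of $\mathcal Y^n$. Fix $m$ with $m^2>2n(n-1)$. Put $d_{ij}(y)=y_i-y_j$, and let $I$ be the ideal of $\bigcup_Gd_{ij}^{-1}(Y[m])$. Call a translate of a partial diagonal $Y^s\subseteq Y^n$ a *flat of rank $s$*. It suffices to prove the following, and apply it with $Z=Y^n$ and $M=[m]^*\Theta^{\boxtimes n}$.

*Claim. If $Z$ is a flat of rank $s$ and $M-2n(s-1)\Theta^{\boxtimes n}$ is ample on $F^n$, then $I\otimes^L\mathcal O_Z\otimes M$ is good.*

First, $\mathcal O_Z\otimes M$ is good for every ample $M$. Indeed, the closure of $Z\times\mathbf C^*$ in $\mathcal Y^n$ is smooth over the $t$-line. Its central fibre is the product of a linear space and a translated abelian subvariety of $F^n$, on which $M$ has no higher cohomology.

Second, for a non-zero polynomial $f$, formula (4) with $t=1$ gives a section of $\Theta$ on $Y$. It has degree $\deg f$ in $z$, and its leading coefficient is a multiple of $\vartheta$. In the ruled surface compactifying $Y$, its divisor therefore meets the section at infinity once, transversally. As $Y\cong(\mathbf C^*)^2$ analytically, $Y$ contains no complete curve, so this divisor is irreducible.

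Choose two such sections, of different degrees, vanishing on the finite set $Y[m]$. They generate an ideal $\mathfrak c$ of finite colength, with resolution
$$0\to\Theta^{-2}\to(\Theta^{-1})^{\oplus2}\to\mathfrak c\to0.$$

We prove the claim by induction on $s$. Let $G'\subseteq G$ be the set of pairs for which $d_{ij}$ is constant on $Z$, and define $I'$ like $I$, using $G'$. The ideal $I'$ is pulled back from the quotient $Y^n/Y^s$, and $Z$ is a fibre of the quotient map. Hence $I'\otimes^L\mathcal O_Z$ is a sum of complexes $\mathcal O_Z[b]$ with $b\ge0$. If $s=1$ then $I=I'$, and we are done.

Otherwise let $K$ be the derived tensor product of the ideals $d_{ij}^*\mathfrak c$ for $(i,j)\in G\setminus G'$. The class $n\Theta^{\boxtimes n}-\sum_{i<j}d_{ij}^*\Theta$ is nef. So $K$ and its partial products are complexes, in degrees $\le0$, of sums of line bundles $M'^{-1}$ with $2n\Theta^{\boxtimes n}-M'$ nef.

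Since $I'\cdot\prod d_{ij}^*\mathfrak c\subseteq I$, the natural map
$$I\otimes^LK\otimes^L\mathcal O_Z\otimes M\longrightarrow I\otimes^L\mathcal O_Z\otimes M\tag{6}$$
factors through the good complex $I'\otimes^LK\otimes^L\mathcal O_Z\otimes M$. It is thus zero on $\mathsf h^i$ for $i>0$.

On the other hand, for $(i,j)\in G\setminus G'$ the map $d_{ij}:Z\to Y$ is smooth, and its fibres are flats $Z'$ of rank $s-1$. So the cone of (6) is an iterated extension of complexes $I\otimes^L\mathcal O_{Z'}\otimes^LK'\otimes M$, with $K'$ a partial product. These are good by induction. Hence (6) is also onto on $\mathsf h^i$ for $i>0$, which proves the claim. •

Proof of Theorem 3.1: Throughout we tensor with $\rho$ and take invariants. Let $h$ be the right hand side, and $h'$ the generic value of the left hand side. For each $n$ this value is attained off a discrete set of $t$.

The sheaf $\mathcal M$ is flat over the disc, so by Grauert's theorem its cohomology is computed near $t=0$ by a finite free complex. Hence $H^i(\mathcal M/t^r)$ has dimension $rh'+O(1)$ and a bounded number of generators over $\mathbf C[t]$. By (5), Proposition 3.5 and the Leray spectral sequence, the kernel and cokernel of
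$$H^i(\mathcal H_r)\to H^i(\mathcal M/t^r)$$
are killed by a fixed power of $t$.

By Proposition 3.3, $\mathcal H_r$ is filtered by $r$ copies of $\mathcal Q$. So the source has dimension at most $rh$, and $h'\le h$. If $d\ne2n$, the source is free of rank $h$ over $\mathbf C[t]/t^r$ by Proposition 3.4. If only one cohomology group is non-zero, the same follows from the filtration. In both cases the kernel has bounded dimension, so $h'=h$. •

## §4. Equations and syzygies of the secant varieties.

Fix $k\ge1$ and $d\ge6k-1$. By constructibility, the following are constant on a dense Zariski open subset of the irreducible moduli space: the Betti numbers of $I_k$, the normality of $S/I_k$, and the dimension of the span of all pfaffians of the kind in Theorem A. We may therefore take $A=A_t$, with $\tau_1,\tau_2,t$ very general and $t$ small.

Theorem 3.1 and Lemma 2.2 give
$$\dim T^i_{k,n}\le\tfrac dn\,h^i\big(\mathbf P^{n-1},(\wedge^k\mathcal K_n)(d-n)\big),\tag{7}$$
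with equality if $d\ne2n$. Equality also holds if $k=1$ and $d=2n$, since then only $h^1$ can be non-zero, by Proposition 2.3 (iii) and (v). Proposition 2.3 now shows that $T^i_{k,n}=0$ in each of the following cases:
$$i>0,\ 3n<d;\qquad\quad i=k+1,\ n\le d-2k;\qquad\quad i\ge k+2.\tag{8}$$

**Theorem 4.1.** *If $d\ge6k+1$, then $S/I_k$ is normal and Theorem B holds.*

Proof: We have $T^i_{k,n}=0$ for all $n>k$ and $i\ge n-k$. To see this, use the three cases of (8) for $n\le2k$, $n=2k+1$ and $n\ge2k+2$ respectively. By induction on $n$, Proposition 1.2 gives $H^i_{k,n}=0$ for all $i>0$, and
$$\beta_{j,n}(I_k)=\dim T^{n-k-1-j}_{k,n}.\tag{9}$$
Theorem B follows from (7), (8) and Proposition 2.3 (ii). The same vanishing holds for all $l\le k$, so $S/I_k$ is normal by Proposition 1.3 a). •

**Theorem 4.2.** *For $d\ge6k-1$ and $p\ge0$, $\sigma_k(A)$ has property $N_{k+1,p}$ if and only if $d\ge6k+3p+1$.*

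Proof: Suppose $d\ge6k+3p+1$. Let $j<p$ and $i=n-k-1-j>0$. If $i\le k$, then $n\le2k+p<d/3$. If $i=k+1$, then $n\le2k+p+1\le d-2k$. So $\beta_{j,n}(I_k)=0$ in every case, by (8) and (9).

Conversely, suppose $d\le6k+3p$, and put $n=\lceil d/3\rceil$. Then $2k\le n\le2k+p$ and $n<d-n\le2n$. Equality holds in (7), and Proposition 2.3 (iv) gives $T^k_{k,n}\ne0$.

If $d>6k$, then $j=n-2k-1$ satisfies $0\le j<p$, and $\beta_{j,n}(I_k)\ne0$ by (9). So $N_{k+1,p}$ fails.

If $d=6k-1$ or $6k$, then $n=2k$. By (8) and Proposition 1.2 we have $H^i_{k,q}=0$ for $i>0$ and $q<2k$, and then $H^1_{k,2k}=T^k_{k,2k}\ne0$. On a surface of Picard number one, a polarization of type $(1,d)$ is $l$-very ample exactly when $d\ge2l+3$ [BS]. As $d\ge4k+1$, Proposition 1.3 b) shows that $S/I_k$ is not normal. •

**Theorem 4.3.** *If $d\ge6k+4$, then $I_k$ is generated by pfaffians as in Theorem A b).*

Proof: Put $n=k+1$. Let $\Lambda=\mathcal Q^{\mathfrak S_n}$ be the line bundle of symmetric sections of $L^{\boxtimes n}$ vanishing to order four on $\Delta$. It restricts to $\mathcal O(d-4n)$ on $\mathbf P$. By Theorems 4.1 and 4.2, $I_k$ is generated by $(I_k)_n$, which has dimension
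$$h^0(\Lambda)=\frac d{k+1}\binom{d-3k-4}k.$$
A matrix of linear forms of rank at most $2$ on $A$ has rank at most $2k$ on $\sigma_k(A)$. So the pfaffians in question lie in $I_k$. It suffices to construct families of them whose limits at $t=0$ span $H^0(\Lambda)\subseteq S^nH^0(L)$.

Choose $B\in\operatorname{Pic}^{2n}(E)$, a section $h$ of $L\otimes B^{-2}$ with simple zeros, and a non-trivial $\alpha\in\operatorname{Pic}^0(F)$. Tensoring $h$ with a generator of $H^1(F,\alpha^2\otimes\Theta^{-1})$ defines an extension
$$0\to(L\otimes B^{-1})\boxtimes\alpha\to\mathcal E_0\to B\boxtimes(\Theta\otimes\alpha^{-1})\to0.$$
We have $\pi_*\mathcal E_0=B$ and $R^1\pi_*\mathcal E_0=0$. The bundle $\mathcal E_0$ is stable on the fibres where $h\ne0$, hence simple. By Serre duality its traceless endomorphisms have no $H^2$. So it extends, for small $t$, to a bundle $\mathcal E$ on $\mathcal A$ with determinant $\mathcal L$.

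A basis $f_1,\dots,f_{2n}$ of $H^0(B)=H^0(\mathcal E_0)$ extends to sections $\tilde f_i$ of $\mathcal E$. The matrix $(\tilde f_i\wedge\tilde f_j)$ is a skew matrix of linear forms, of rank at most two on $A_t$. We compute it modulo $t^2$.

Over a small disc in $E$, let $\varsigma$ generate $\pi_*\mathcal E_0$. Since $R^1\pi_*\mathcal E_0=0$, it has a lift $\tilde\varsigma$ modulo $t^2$. For the same reason there is a multivalued section $\varsigma'$ of $\mathcal E_0$, of period $1$ in $w$, with $\varsigma'(w+\tau_2)=\varsigma'(w)-\varsigma$. The lifts of $f(z)\varsigma$ are $f\tilde\varsigma+tf'\varsigma'$, up to multiples of $t\varsigma$. The product $\varsigma\wedge\varsigma'$ defines a global section $h_1$ of $L\otimes B^{-2}$, and
$$\tilde f_i\wedge\tilde f_j\equiv t\,h_1\,(f_if_j'-f_i'f_j)\pmod{t^2}.$$

On a fibre where $h\ne0$, stability shows that $\varsigma$ has no zero. If $h_1$ vanished there, $\varsigma'/\varsigma$ would be an entire function with additive periods $0$ and $-1$, which is impossible. On a fibre where $h=0$ the extension splits. The components of $\varsigma$ and $\varsigma'$ in $\alpha$ then vanish, so $h_1=0$ there. Comparing degrees, $h_1$ is a non-zero constant multiple of $h$.

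Divide the matrix by $t$ and let $t\to0$. Up to a constant, the polarization of the limiting pfaffian is
$$h(z_1)\cdots h(z_n)\,\det\big(f_i(z_1),f_i'(z_1),\dots,f_i(z_n),f_i'(z_n)\big).$$
This determinant is $\delta^4$ times the determinant of $H^0(B)\to H^0(B|_{2D})$, where $D=\sum z_i$. The latter is $a^*\psi_B$, where $\psi_B$ is a section of a line bundle $N$ of degree four on $E$. Its zeros are the four points $a(D)$ with $2D\in|B|$.

Fix $B^2$. This fixes $N$, and every $N\in\operatorname{Pic}^4(E)$ arises in this way. The divisors of the four sections $\psi_B$ are permuted by $E[4]$. As the theta group acts irreducibly on $H^0(N)$, these sections span it. The sections $h^{\boxtimes n}$ span
$$S^nH^0(L\otimes B^{-2})=H^0(a_*\Lambda\otimes N^{-1}).$$
Therefore the limits span the image of
$$\bigoplus_{N\in\operatorname{Pic}^4(E)}H^0(a_*\Lambda\otimes N^{-1})\otimes H^0(N)\longrightarrow H^0(\Lambda).$$
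Since $d>4n$, none of the bundles $a_*\Lambda\otimes N^{-1}$ and $N$ has $H^1$. For two bundles on an abelian variety all of whose twists by $\operatorname{Pic}^0$ have no higher cohomology, such a sum of multiplication maps is surjective ([PP], Theorem 2.5). •

*Remark 4.4.* Let $d>6k$ and $k<n<d/3$. By Proposition 2.3 (i), the only Betti number of degree $n$ is an Euler characteristic. By (1), it is
$$\beta_{n-k-1,n}(I_k)=\frac dn\cdot\Big(\text{coefficient of }u^kx^{d-n}\text{ in }\frac{(1+ux^2)^{2n}}{(1+u)(1+ux)^n(1-x)^n}\Big).$$

*Example 4.5.* The chordal variety $\sigma_2(A)$ is not projectively normal for $d=11,12$. For $d=13,14,15$ it is projectively normal, but its ideal needs quintic generators. From $d=16$ on its ideal is generated by $6\times6$ pfaffians, eighty of them when $d=16$.
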